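\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bff}{\mathbb F}
\newcommand{\bk}{\mathbb K}
\newcommand{\bo}{\mathbb O}
\newcommand{\M}{\mathcal M}
\newcommand{\p}{\mathfrak p}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{The ground fields of arithmetic hyperbolic reflection groups in dimensions at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ground fields of arithmetic hyperbolic reflection groups in dimensions at least 6 are exactly $\bq$, $\bq(\sqrt2)$ and $\bq(\sqrt5)$. In dimensions at least 4 there are exactly eight ground fields: these three, $\bq(\sqrt3)$, $\bq(\sqrt{13})$, $\bq(\sqrt{17})$, $\bq(\cos(2\pi/7))$ and $\bq(\cos(2\pi/9))$.
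\end{abstract}

\section{Introduction}

Vinberg \cite{Vin1} attached to every arithmetic hyperbolic reflection group a totally real number field $\bk$, its ground field. By results of Nikulin, Long, Maclachlan, Reid, Agol, Belolipetsky, Storm and Whyte, only finitely many fields arise in this way. See the survey \cite{Bel}.

In \cite{Nik1}, Nikulin proved that in dimensions $n\ge6$ the ground field belongs to certain finite sets of fields and has degree at most $120$. In \cite{Nik2}, he lowered this to $25$. Together with the bounds $9$ for $n=3$ by Belolipetsky and Linowitz \cite{BL} and $7$ for $n=2$ by Linowitz \cite{Lin}, this gives $25$ in all dimensions. As far as we know, it is the best published bound for $n\ge 4$ and for $n\ge6$. Bogachev \cite{Bog} discusses how to lower it slightly, and Kolpakov \cite{Kol} recently obtained $n\le15$ for compact arithmetic chambers.

Here we find the fields themselves. In Theorem \ref{th6} we show that for $n\ge6$ they are exactly
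\begin{equation}\label{F6}
\bq,\quad \bq(\sqrt2),\quad \bq(\sqrt5).
\end{equation}
In Theorem \ref{th4} we show that for $n\ge4$ they are exactly these three and
\begin{equation}\label{F4}
\bq(\sqrt3),\quad \bq(\sqrt{13}),\quad \bq(\sqrt{17}),\quad \bq(\cos\tfrac{2\pi}7),\quad \bq(\cos\tfrac{2\pi}9).
\end{equation}
All eight occur for $n=4$. The field $\bq(\sqrt{13})$ occurs for $n=5$, so the range $n\ge6$ in Theorem \ref{th6} cannot be extended. We do not decide which of the other four fields \eqref{F4} occur in dimension exactly $5$.

In Sect.~\ref{geom} we bound from below the volumes of the faces of codimension one and two of an acute-angled polyhedron. In Sect.~\ref{siegel} we compute these volumes for a fundamental chamber by Siegel's formula. The comparison in Sect.~\ref{appl} leaves a few lattices, which we exclude in Sect.~\ref{exc}. Examples are given in Sect.~\ref{examples}.

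Several ideas have predecessors. A geometric inequality is compared with an arithmetic volume formula in the spectral method (see \cite{Bel}). Mass formulae were applied to reflective lattices over $\bz$ in \cite{SW,Ess}, and volumes of mirrors to automorphic forms in \cite{Bru,Ma}. Proposition \ref{iso} refines the linear isoperimetric inequality \cite{Yau}. Projections of an interior point to faces underlie Nikulin's narrow faces, and also \cite{Bog,Kol}. Non-reflectivity proofs by symmetries of the chamber go back to Vinberg and Bugaenko \cite{Bug3}.

\section{Some basic facts about hyperbolic lattices and their roots}\label{basic}

Let $W$ be an arithmetic reflection group of dimension $n\ge4$ with ground field $\bk\ne\bq$. We may assume that $W$ is a maximal reflection group. By \cite{Vin1}, it is generated by reflections $s_e$ of a quadratic space $(V,Q)$ over $\bk$. This space has signature $(n,1)$ for the identity embedding $\sigma^{(+)}$ and is positive definite for the others. The chamber $\M$ of $W$ is compact. We call $e$ a {\it root} if $s_e\in W$, and put $(x,y)=Q(x+y)-Q(x)-Q(y)$.

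We denote by $\bo$, $d$, $D$ the ring of integers, degree and discriminant of $\bk$. Let $h_2$ and $h_2^+$ be the orders of the class group and of the narrow class group modulo squares. There are $h_2^+$ square classes of totally positive elements with all valuations even. A prime $\p$ has norm $q$, valuation $v$ and uniformizer $\varpi$. Data on fields of small discriminant are taken from the tables \cite{LMFDB}.

\subsection{Regular lattices}

For a lattice $L\subset V_\p$ on which $Q$ is integral, put
$$L'=\{x\in L\mid (x,L)\subset\p,\ Q(x)\in\p\}.$$
Then $Q/\varpi$ is integral on $L'$. We call $L$ {\it regular of type $(r,s)$} if the same operation applied to $(L',Q/\varpi)$ gives $\varpi L$, and $\dim L/L'=r$, $\dim L'/\varpi L=s$. Then $(L',Q/\varpi)$ is regular of type $(s,r)$. We call these two lattices the {\it parts} of ranks $r$ and $s$. A {\it unit vector} of a part is a vector on which its form takes a unit value.

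\begin{lemma}
The group $W$ preserves a lattice $L\subset V$ which is regular at every prime. A vector $e$ with totally positive $Q(e)$ is a root if and only if at every prime it is proportional to a unit vector of one of the two parts.
\end{lemma}

\begin{proof}
Take $L$ maximal among invariant lattices on which $Q$ is integral. Locally, $\varpi^{-1}(L')'$ is such a lattice and contains $L$, so $L$ is regular. If $e$ is primitive in $L$, then $s_e$ preserves $L$ if and only if $(e,L)\subset Q(e)\bo_\p$. If here $Q(e)\in\p$, then $e\in L'-\varpi L$, and the same argument for $L'$ shows that $Q(e)/\varpi$ is a unit. Conversely, a reflection which preserves one part preserves the other, and $W$ is maximal.
\end{proof}

The parity of $v(Q(e))$ tells in which part a root lies. A prime is {\it bad} if $rs\ne0$, and {\it good} otherwise. We have a Jordan splitting $L=M_0\perp M_1(\varpi)\perp Z$ with even unimodular $M_0$, $M_1$ of ranks $2[r/2]$, $2[s/2]$. Here $Z$ has rank at most one, unless $r,s$ are both odd. In that case it is a unit multiple of the norm form of the integers of a ramified quadratic extension.

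An even unimodular lattice has sign $\eta=+$ if it is split, and $\eta=-$ otherwise. For odd $r\ge3$, the sign of $M_0$ can be chosen at will. For even $n$, the sign of the part of even rank is an invariant, and we write $(r,s)^\eta$.

Put $\kappa=v(\det L)$ for odd $n$ and $\kappa=v(\det L/2)$ for even $n$. Then $\kappa=s$, except that $\kappa\ge s+1$ when $\p\mid2$ and $r,s$ are odd. For a root, $r,s,\kappa$ always refer to the part in which it lies. We use three rules.

\smallskip
(A) Let $\psi$ be a quadratic character of the narrow class group. Each root has odd $v(Q(e))$ at an even number of primes with $\psi(\p)=-1$. If the extension attached to $\psi$ is totally complex, then each root has odd $\kappa$ at an odd number of such primes. Indeed, up to squares, $\prod\p^\kappa$ is generated by an element which is negative only for $\sigma^{(+)}$.

(B) The number of primes with $\eta=-$ is congruent to $d$ modulo $2$ if $n=4$, and is odd if $n=6$. This is reciprocity for the even Clifford algebra.

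(C) If all roots lie in the same part at $\p$, we replace this part by a maximal lattice containing it. This does not change $W$, and then $s\le2$. By (A), this applies if $\p$ is the only bad prime with $\psi(\p)=-1$.

\subsection{Symmetries of the chamber}

The group $H$ of automorphisms of $L$ preserving $\M$ is finite. It fixes an interior point $o$ of $\M$. For the outward root $e$ of a wall, put $\ell(e)=-(e,o)>0$.

In Sect.~\ref{exc}, the field has class number one, and its units take all signs at the embeddings other than $\sigma^{(+)}$. In this situation, a hyperbolic lattice of rank $\ge3$ which has a binary even unimodular summand at each prime is unique in its genus \cite[102:7, 104:5]{OM}. We refer to this as {\it uniqueness}.

\begin{lemma}\label{equal}
In this situation, let $L$ be maximal and $n\ge5$. Let $(a,b)$ and $(a',b')$ be two pairs of roots of walls with the same unimodular Gram matrix and with angle $\pi/6$ or $\pi/12$. Then $\ell(a)=\ell(a')$ and $\ell(b)=\ell(b')$.
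\end{lemma}

\begin{proof}
By cancellation and uniqueness, an automorphism of $L$ preserving the hyperbolic space sends the first pair to the second. By the classification of finite reflection groups, a mirror which crosses the subspace orthogonal to $a',b'$ is perpendicular to both. So the reflections fixing $a',b'$ act transitively on the faces in this subspace, and we can correct the automorphism to an element of $H$.
\end{proof}

\section{Two inequalities for acute-angled polyhedra}\label{geom}

Let $V_j$ be the total volume of the faces of codimension $j$ of $\M$.

\begin{proposition}\label{iso}
For a compact acute-angled hyperbolic polyhedron $\M$ of dimension $n$,
\begin{align}
V_1/V_0&>3.567\quad(n=4),& V_1/V_0&>1.268(n-1)\quad(n\ge5),\label{I1}\\
V_2/V_0&>7.5\quad(n=4),& V_2/V_0&>22\quad(n=6).\label{I2}
\end{align}
\end{proposition}

\begin{proof}
Fix an interior point $o$, and let $\varphi$ be the hyperbolic cosine of the distance from $o$. For a face $G$, let $B_G$ be the square of the projection of the unit vector $o$ to the normal space of $G$. The minimum of $\varphi$ on the plane of $G$ is $\varphi_G=\sqrt{1+B_G}$. Put $X_G=\sqrt{B_G}/\varphi<1$.

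If $R$ is a facet of $G$, the outward normal derivative of $\varphi|_G$ along $R$ is a constant $b_{G,R}$, and $B_R=B_G+b_{G,R}^2$. For adjacent facets $F,F'$ of $\M$, acuteness gives $b_{F,F\cap F'}\ge b_{\M,F'}>0$. The polyhedron is simple and its faces are acute-angled \cite{Vin3}, so this can be iterated. If $R$ has codimension $j+1$, write $B_R$ as a sum along a flag. Comparing terms, we get $\sum_G b_{G,R}^2\ge B_R$, where $G$ runs over the $j+1$ faces having $R$ as a facet. Hence
\begin{equation}\label{sumX}
\sum_G X_G^2\le j\quad\text{on }R.
\end{equation}

On a face $G$ of dimension $m$, we have $\Delta\varphi=m\varphi$ and $|\nabla\varphi|^2=\varphi^2-\varphi_G^2$. The divergence theorem gives
\begin{equation}\label{cone}
\int_Gf(\varphi)=\sum_Rb_{G,R}\int_RT_Gf,\qquad
T_Gf=\int_0^1\frac{u^{m-1}f(\varphi_u)}{\varphi_u}\,du,
\end{equation}
where $\varphi_u^2=(1-u^2)\varphi_G^2+u^2\varphi^2$. The ratio $T_Gf/T_G1$ is the mean of $f(t)$ over $[\varphi_G,\varphi]$ with weight $(t^2-\varphi_G^2)^{m/2-1}$. Take $f(t)=B_G/t^2$ and compare with the weights for $m=2$ and $m=4$. We find that this mean is at most $\theta(X_G^2)$, where
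$$\theta(w)=\sqrt w\quad(m=2,3),\qquad \theta(w)=3w/(1+2\sqrt w)\quad(m\ge4).$$
Both functions are increasing and concave. At a point of $R$, the weight $b_{G,R}T_G1$ decreases as $B_G$ increases. So Chebyshev's sum inequality, Jensen's inequality and \eqref{sumX} give
\begin{equation}\label{mean}
\sum_{{\rm codim}\,G=j}\int_GX_G^2\le\theta\Bigl(\frac j{j+1}\Bigr)V_j .
\end{equation}
Since $\Delta\log\varphi>n-1$ on $\M$, we have $(n-1)V_0<\sum_F\int_FX_F$, summed over the facets. The Cauchy--Schwarz inequality and \eqref{mean} for $j=1$ now give \eqref{I1}.

For \eqref{I2}, apply \eqref{cone} to $X_F$. On $R\subset F$, put $x=X_F$ and $y=b_{F,R}/\varphi$, so that $x^2+y^2=X_R^2$. The integrand on $R$ is at most
$$xy\int_0^1\frac{u^{n-2}\,du}{x^2+u^2(1-x^2)}\le\frac{3}{n-1}\,y\,\Gamma(x),\qquad
\Gamma(\cos t)=\frac{\cos t\,(\sin t-t\cos t)}{\sin^3t}.$$
With $x=\cos t$, the function $t-(14+x)\sin t/(9+6x)$ has derivative $6(1-x)^3/(9+6x)^2\ge0$. Therefore
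$$\Gamma(x)\le\frac{x(9+x)}{3(1+x)(3+2x)}\le0.1401+0.2477x,$$
where we bounded the concave middle term by its tangent at $1/2$. It follows that $y\Gamma(x)\le0.052+0.18(x^2+y^2)$. Each $R$ lies in two facets, so \eqref{mean} for $j=2$ gives
$$(n-1)^2V_0<6\bigl(0.052+0.18\,\theta(2/3)\bigr)V_2 .$$
Here $\theta(2/3)<0.8165$ for $n=4$ and $\theta(2/3)<0.7596$ for $n=6$.
\end{proof}

\section{Volumes of faces of an arithmetic chamber}\label{siegel}

\subsection{Siegel's formula}

For a local lattice $N$, let $\rho_N(t)$ be the density of the distribution of $Q$ on $N$ at $t$. Let $\rho_N(T)$ be the joint density of $Q(e),Q(f),(e,f)$ on $N\times N$, where $T$ is the Gram matrix of $e,f$. In local factors we rescale so that the first root is a unit vector of the part $L$. Let $\omega_j$ be the volume of the unit $j$-sphere, and put
$$b_n=\omega_{n-1}\,\omega_n^{d-1}\,2^{d[(n-1)/2]}D^{-n/2},\qquad c_n=2^{-d-1}b_nb_{n-1}.$$
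Below, $a,a'$ run over the totally positive square classes of $\bk$.

\begin{proposition}
We have
\begin{equation}\label{S1}
V_1/V_0=b_n\sum_a\prod_\p\delta_\p(a),\qquad \delta_\p(a)=q^{-\kappa/2}\rho_L(a),
\end{equation}
and, for even $n$,
\begin{equation}\label{S2}
V_2/V_0\le c_n\Bigl(\sum_{a,a'}\prod_\p g_\p(a,a')+\sum_mN_{\bk/\bq}\bigl(\sin^2\tfrac\pi m\bigr)^{n/2-1}\sum_a\prod_\p g^{(m)}_\p(a)\Bigr).
\end{equation}
Here $m\ge3$ is odd and $\cos(\pi/m)\in\bk$. The factor $g_\p$ refers to orthogonal pairs with $Q(e)=a$, $Q(f)=a'$. The factor $g_\p^{(m)}$ refers to pairs with $Q(e)=Q(f)=a$, $(e,f)=-2a\cos(\pi/m)$. If $e,f$ lie in the same part, the factor is $q^{-s}\rho_L(T)$. If they lie in different parts, with $e$ in the part of even rank, it is $q^{-n/2}\rho_L(a)\rho_{L'\cap e^\perp}(a')$.
\end{proposition}

\begin{proof}
For $j=1,2$, the $j$-tuples with Gram matrix $T$ form a homogeneous space of ${\rm Spin}(V)$ with simply connected semisimple stabilizer. For such a space, Siegel's formula \cite[Theorem 4.2]{BR} says the following. Consider the rational points subject to compact open conditions at the finite primes. The sum of the covolumes of their stabilizers, over the orbits of the corresponding congruence group, divided by the covolume of this group, equals the Tamagawa measure of these conditions.

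Normalize the invariant form so that it gives the Riemannian measure on frames at the real places. Then each definite place contributes $\omega_n$ for $j=1$ and $\omega_n\omega_{n-1}$ for $j=2$. A finite prime contributes $|\det T|^{-(n-j)/2}|\det L|^{j/2}$ times the local density, and the discriminant contributes $D^{-n/2}$, respectively $D^{-(2n-1)/2}$. Multiplying by $\omega_{n-1}$, respectively $\omega_{n-1}\omega_{n-2}$, we get the volume of the subspaces orthogonal to the tuples, per unit volume of the hyperbolic space.

A mirror has two sides and two roots $\pm e$. This gives \eqref{S1}. A subspace of codimension two which lies on $m$ mirrors borders $2m$ chambers. It carries $4m$ ordered orthogonal pairs if $m$ is even, and $4m$ ordered pairs with angle $\pi-\pi/m$ if $m$ is odd. This gives \eqref{S2}. For different parts, the conditions $f\in L'$, $(e,L')=\p$, $v(Q(f))=1$ contribute $q^{-r}\cdot q\cdot q$, and $\det T$ contributes an extra $q^{n/2-1}$.
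\end{proof}

\subsection{Local factors for one root}\label{loc1}

For even unimodular $M$ of rank $2j$ and sign $\eta$,
\begin{equation}\label{rhoM}
\rho_M(t)=(1-\eta q^{-j})\sum_{i=0}^{v(t)}(\eta q^{1-j})^i .
\end{equation}
Also, $\rho_{M\perp N}(t)$ is the mean of $\rho_M(t-Q(y))$ over $y\in N$. For a regular lattice and a unit $a$, we obtain the following.

If $r=2j$, then $\rho_L(a)=1-\eta q^{-j}$. If $r=2j+1$ and $\p$ is odd, then $\rho_L(a)=1\pm q^{-j}$. The sign changes when $a$ is multiplied by a non-residue. So if a totally positive element with even valuations is a non-residue at $\p$, we may replace this value by $1$ in a sum over $a$, provided the other factors are replaced by their maxima. We call this {\it averaging at $\p$}.

If $r=2j+1\ge3$, then $\rho_L(t)\le1+q^{-j}$ for all $t$ and all $\p$: take $M_0$ non-split. If $\p\mid2$ and $r$ is odd, the complement of $M_0$ takes each value modulo $\p$ with probability $1/q$. This gives $\rho_L(a)\le1+1/q$ for $r=1$, $s\ge3$, and, with $M_0$ split, $\rho_L(a)\le1+q^{1-2j}$ for $r=2j+1\ge5$.

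Let $f_\p$ be the sum of the maxima of $\delta_\p$ on the two parts. Then
\begin{equation}\label{fp}
f_\p\le(1-q^{-2})^{-1}\quad(n=4),\qquad f_\p\le1+q^{-3}\quad(n\ge5).
\end{equation}
For $n=4$ the bounds for $\delta_\p$ are as follows. The values in parentheses are for $\eta=+$.
$$\begin{array}{c|c|cc|cc}
q&\text{good}&r=4&r=1&r=3&r=2\\\hline
2&1.125&0.8839\ (0.5304)&0.375&0.75&0.5304\ (0.1768)\\
3&1.1112&0.6416\ (0.5133)&0.2223&0.4445&0.2567\ (0.1284)\\
4&1.0157&0.5313\ (0.4688)&0.0782&0.3125&0.1563\ (0.0938)\\
5&1.04&0.4652\ (0.4294)&0.08&0.24&0.1074\ (0.0716)
\end{array}$$
A bad prime with $q\ge7$ has $f_\p<0.43$.

\subsection{Local factors for two roots}\label{loc2}

Let $n$ be even and $L_e=L\cap e^\perp$. For odd $\p$, the lattice $L_e$ is regular of type $(r-1,s)$, and $\rho_L(T)$ is $\rho_L(a)\rho_{L_e}(a')$, respectively $\rho_L(a)\rho_{L_e}(a\sin^2(\pi/m))$. So Sect.~\ref{loc1} applies. At a good odd prime, $g_\p\le1$ and $g_\p^{(m)}\le\sum_{i=0}^{v(\sin^2(\pi/m))}q^{i(1-n/2)}$. For any $\p\nmid m$, counting modulo $\p$ gives
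$$g_\p^{(m)}=q^{-s}(1-q^{1-r})\quad\text{or}\quad q^{-s}(1-\eta q^{-r/2})(1+\eta\eta'q^{1-r/2})$$
for odd or even $r$ respectively, where $\eta'$ is the sign of $T$.

\begin{lemma}\label{dyadic}
Let $n=4$ and $\p\mid2$.

{\rm(a)} If both roots lie in a part of rank $4$, then $g_\p\le q^{-1}(1-\eta q^{-2})(1+q^{-2v(2)-1})$.

{\rm(b)} If $\p$ is good, then $g_\p\le2$. If also $v(2)=1$, then $g_\p\le1.169$ for $q=4$ and $g_\p\le1.01$ for $q=16$.

{\rm(c)} The sum of the maxima of $g_\p$ over the four positions of the two roots is at most $1.73$ for the types $(4,1)^-$, $(3,2)^-$ with $q=2$, $v(2)=2$. It is at most $0.46$ for the type $(4,1)^-$ with $q=4$, $v(2)=1$.
\end{lemma}

\begin{proof}
Let $e$ lie in the part of even rank. Then $L_e$ is regular with parts of ranks $3$ and $1$, and its summand $Z$ has discriminant of valuation $2v(2)+1$. By local class field theory, $Q$ is uniformly distributed modulo $4$ on $Z$. Take the remaining binary summand non-split. By \eqref{rhoM}, the density of a unit is at most $1+q^{-2v(2)-1}$ in the part of rank $3$, and at most $1+q^{1-2v(2)}$ in the part of rank $1$. This proves (a).

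Let $r$ be odd. Write $L=\bo_\p w\perp N$ and $e=zw+y$. If $(e,L)=\p^i$, then $e$ contributes $q^i\rho_{L_e}(a')$ to $\rho_L(T)$. For $1\le i\le v(2)$, we have $(e,L)\subset\p^i$ exactly when $y\in\varpi^iN^*$. Then $z$ is determined modulo $\p^i$. Hence the part $\mu_i$ of $\rho_L(a)$ given by these $e$ satisfies
$$\mu_i\le q^{-3i}(1+q^{-2})\quad(s=0),\qquad\mu_i\le q^{s-1-3i}(1+q^{-s/2})\quad(s>0,\ \eta=-).$$
In these cases, $y$ lies in a binary summand of $N$ whose complement is unimodular or is $\varpi$ times a non-split plane. This complement splits off $L_e$, and \eqref{rhoM} gives $\rho_{L_e}(a')\le1+1/q$. Thus
$$\rho_L(T)\le(1+1/q)\Bigl(\rho_L(a)+\sum_{i=1}^{v(2)}(q^i-q^{i-1})\mu_i\Bigr).$$
This gives $g_\p\le2$ in (b). The three sums in (c) are at most
$$0.645+0.704+0.288,\qquad 0.739+0.774+0.211,\qquad 0.270+0.167+0.022 .$$

Finally, let $\p$ be good and $v(2)=1$. Then $L_e$ is even unimodular, or is the sum of a non-split plane and a form $ux^2+u'y^2$ with units $u,u'$. This form is congruent to $a'$ modulo $4$ with probability at most $2/q^2$. So the factor $1+1/q$ can be replaced by $1+q^{-2}+2q^{-3}$.
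\end{proof}

For $n=6$ and $q=8$, $v(2)=1$, the same argument gives $g_\p\le1.02$ if $\p$ is good, and $g_\p<0.0002$ for two roots in a part of rank $1$.

\section{Application to ground fields of arithmetic hyperbolic reflection groups}\label{appl}

\begin{theorem}\label{th4}
A field is the ground field of an arithmetic hyperbolic reflection group of some dimension $n\ge4$ if and only if it is one of the eight fields \eqref{F6}, \eqref{F4}. Each of them occurs for $n=4$. In particular, the largest degree is $3$.
\end{theorem}

\begin{theorem}\label{th6}
A field is the ground field of an arithmetic hyperbolic reflection group of some dimension $n\ge6$ if and only if it is $\bq$, $\bq(\sqrt2)$ or $\bq(\sqrt5)$. In particular, the largest degree is $2$. The conclusion fails for $n\ge5$.
\end{theorem}

Existence is shown in Sect.~\ref{examples}. The exclusion of all other fields occupies this section and the next. For given parities of valuations there are at most $h_2^+$ classes $a$, so $V_1/V_0\le h_2^+b_n\prod f_\p$.

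\subsection{Reduction to twelve fields}

We use Poitou's inequality \cite{Poi} for a totally real field of degree $d$:
\begin{multline*}
\log D\ge d\Bigl(\gamma+1+\log4\pi-\int_0^\infty(1-f)\Bigl(\frac1{\sinh x}+\frac1{2\cosh^2(x/2)}\Bigr)dx\Bigr)\\
-4\int_0^\infty f\,dx+4\sum_{\p,\,i\ge1}\frac{f(i\log q)\log q}{1+q^i}.
\end{multline*}
It holds for even Schwartz functions $f\ge0$ with $f(0)=1$ and non-negative Fourier transform. For $f=e^{-x^2/50}$ (using $1-f\le x^2/50$) and for $f=\cosh^{-2}(x/2)$, it gives
\begin{equation}\label{P}
\log D\ge3.958d-25.1,\qquad \log D\ge3.274d-8+\frac{\log\zeta_\bk(2)}{0.22}.
\end{equation}
For the last term, one checks that $-\log(1-q^{-2})\le0.22\cdot16\log q\sum_iq^i(1+q^i)^{-3}$ for each $q$.

We have $b_{n+2}/b_n\le\frac54(4\pi/5)^d/D<1$ for $D\ge12$. Now let $\bk$ be none of the eight fields. Then $b_5/b_4<1.132\,(3\pi/4)^d/\sqrt D<1.42$. So for every $n\ge4$, \eqref{I1} and \eqref{fp} imply
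\begin{equation}\label{star}
D^2<0.211\cdot52.64^d\,h_2^+\,\zeta_\bk(2).
\end{equation}

Let $d=2$. By genus theory and $\zeta_\bk(2)\le\zeta(2)^2$, we have $D=21$, $24$, $28$, $29$, $33$, $37$, $40$, $44$, $56$ or $60$. For $D=29,37,44,56$, we have $\zeta_\bk(2)<1.25,\ 1.45,\ 1.56,\ 1.56$, and \eqref{star} fails.

Let $d\ge3$. We have $h_2^+\le2^{[d/2]}h_2$ by \cite{AF}, and $h_2\le\zeta_\bk(2)(d!/d^d)^2D$ by Minkowski's bound. So \eqref{star} gives $d^{-1}\log D<3.83$. Apply \eqref{P} to a totally real unramified extension of $\bk$ of degree $h_2$, and alternate with \eqref{star}. We get successively
$$dh_2<197,\quad d^{-1}\log D<2.85,\quad dh_2<19,\quad d^{-1}\log D<2.41,\quad dh_2\le9 .$$
Eliminating $\zeta_\bk(2)$ from \eqref{P} and \eqref{star}, we also get
$$1.78\log D<0.21+3.244d+\log h_2^+ .$$
For $d=7,8,9$ this contradicts \eqref{P}. For $d=6$ it contradicts the minimal discriminant $300125$. For $d=5$ it leaves only $D=14641$, which has $h_2^+=1$ and fails.

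For $d=3$ we get $D<582$, and for $d=4$ we get $D<5310$. In these ranges $h_2^+\le2$, so $D<394$, respectively $D<2440$. The cubic fields $D=316,321,361$ have $h_2^+=1$ and fail. The quartic fields $D=1600,2048$ have $h_2^+=1$ and $\zeta_\bk(2)<1.37$. For $D=1957,2000,2225,2304$, we have $\zeta_\bk(2)<1.17,\ 1.14,\ 1.16,\ 1.38$. So \eqref{star} fails for these six. There remain
\begin{equation}\label{twelve}
D=21,\,24,\,28,\,33,\,40,\,60;\qquad148,\,169,\,229,\,257;\qquad725,\,1125 .
\end{equation}

\subsection{The twelve fields in dimension $n=4$}

For each possible set of bad primes we bound \eqref{S1} by Sect.~\ref{loc1}, keeping only the terms allowed by (A), (B), (C). For $D=33$ and $D=40$ we average at one prime over $3$. The primes with $q\ge7$, when good, contribute at most $Y=\zeta_\bk(2)\prod_{q\le5}(1-q^{-2})$.

In the table, a star means $\psi(\p)=-1$. The character $\psi$ is totally complex for $D=21,24,28,33,1125$. For $D=229$ only the first statement of (A) is used. A bad prime of type $(4,1)^\eta$ is written $q^\eta$, and one of type $(3,2)^\eta$ is written $\hat q^{\,\eta}$. The last column lists the sets for which the bound exceeds $3.567$. The column before it gives the largest bound among all other sets.
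{\small
$$\begin{array}{r|r|l|c|l|l}
D&h_2^+b_4&q\le5&Y&\text{largest excluded}&\text{remaining}\\\hline
21&9.425&3^*,4,5^*,5^*&1.037&5^-4^-:\ 3.21&3^+;\ 5^+;\ 3^-4^-\\
24&7.216&2^*,3,5^*,5^*&1.019&5^-3^-:\ 3.46&2^+;\ 5^+;\ 2^-3^-;\ 2^-\hat3^-\\
28&5.302&2,3^*,3^*&1.039&3^+:\ 3.54&3^-2^-;\ 3^-\hat2^-\\
33&3.817&2^*,2^*,3&1.028&2^-\hat2^-:\ 3.39&\\
40&2.598&2,3,3,5&1.023&\emptyset:\ 3.46&\\
60&2.309&2,3,5&1.074&\emptyset:\ 3.23&\\
148&4.994&2,5&1.026&\hat2^-5^+:\ 3.35&2^-;\ \hat2^-\\
169&3.831&5,5,5&1.033&5^-:\ 2.34&\\
229&4.172&2^*,4^*&1.041&\hat2^-:\ 3.31&2^-\\
257&3.313&3,5&1.063&3^-:\ 3.17&\\
725&10.955&&1.037&11^+:\ 3.56&\emptyset\\
1125&9.099&5^*&1.031&9^+:\ 3.42&5^+
\end{array}$$}

The cases $D=148$ and $D=725$ are excluded in Sect.~\ref{exc}. To the others we apply \eqref{S2}, which reads $V_2/V_0\le c_4(S+(3/4)^dS_3)$ when $\sqrt5\notin\bk$. In each case there is one starred bad prime, and all roots lie in its part of rank $4$. By Sect.~\ref{loc2} we have the following bounds.
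{\small\renewcommand{\arraystretch}{1.3}
$$\begin{array}{r|l|c|l|l|c}
D&\text{bad}&c_4&S&S_3&V_2/V_0\\\hline
21&3^+&6.073&4\cdot\frac{16}{81}\cdot1.169&2\cdot\frac{64}{243}&7.41\\
21&5^+&6.073&4\cdot\frac{24}{125}\cdot1.169&2\cdot\frac{96}{625}\cdot\frac32&7.03\\
21&3^-4^-&6.073&4\cdot\frac{40}{81}\cdot0.46&2\cdot\frac{40}{81}\cdot\frac{85}{256}&6.65\\
24&2^+&3.806&4\cdot\frac{99}{256}&2\cdot\frac3{16}\cdot\frac32&7.10\\
24&5^+&3.806&4\cdot\frac{24}{125}\cdot2&2\cdot\frac{96}{625}\cdot\frac32&6.84\\
24&2^-3^-&3.806&4\cdot\frac{165}{256}\bigl(\frac{10}{27}+2\cdot\frac{10}{81}\bigr)&2\cdot\frac{15}{16}\bigl(\frac{80}{243}+\frac{20}{729}\bigr)&7.49\\
24&2^-\hat3^-&3.806&4\cdot\frac{165}{256}\bigl(\frac8{81}+2\cdot\frac4{27}+\frac4{81}\bigr)&2\cdot\frac{15}{16}\cdot\frac{32}{81}&5.96\\
28&\text{both}&2.219&4\cdot\frac{10}{27}\cdot1.73&2\cdot\frac{40}{81}\cdot\frac43\cdot\frac{15}{16}&7.23\\
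229&2^-&1.474&4\cdot\frac{45}{64}\cdot1.169&2\cdot\frac{15}{16}\cdot\frac{28}{27}&6.06
\end{array}$$}

Some entries need comment. We average at the odd bad prime in rows 2 and 5--8, where the fundamental unit is a non-residue. In row 1, the ratio $a'/a$ is a residue at the bad prime and $-1$ is not, so $\rho_{L_e}(a')=2/3$. In row 7 we use $\rho_{L_e}(t)\le2$, which follows for the types $(2,2)$ and $(1,3)$ by induction on $v(t)$.

In rows 1 and 6, we omit from $S_3$ the pairs in the part of rank $4$ with $e+2f\in\varpi L$ at the prime over $3$. For such a pair $e+2f$ is a root, so the subspace lies on six mirrors and is already counted in $S$. The remaining pairs give the density $1-q^{-2}$ in place of $\rho_{L_e}(3a/4)$.

For $D=1125$ we have $c_4<5.83$ and $m=3,5,15$. All local factors at the bad prime are at most $144/625$, so
$$V_2/V_0\le5.83\cdot\tfrac{144}{625}\Bigl(4\cdot1.01+2\bigl(\tfrac98\cdot\tfrac{81}{256}+\tfrac{25}{256}+\tfrac1{256}\bigr)\Bigr)<6.7 .$$
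All these bounds contradict \eqref{I2}.

\subsection{The twelve fields in dimensions $n\ge5$}

For $n\ge6$, we have $h_2^+b_n\le3.6$ if $d=2$ and $h_2^+b_n\le0.8$ if $d\ge3$. As $\prod f_\p<1.19^d$, this contradicts \eqref{I1}.

Let $n=5$. We need $V_1/V_0>5.07$. In the order \eqref{twelve}, the values of $h_2^+b_5$ are at most
$$12.93,\ 9.26,\ 6.30,\ 4.18,\ 2.59,\ 1.88;\quad6.08,\ 4.37,\ 4.09,\ 3.06;\quad14.2,\ 9.47 .$$
Now \eqref{fp} excludes $D=40,60,169,229,257$.

For $D=24,28,33,1125$, rule (A) gives a starred prime with odd $\kappa$, at which the part of a root is determined by its parts at the other primes. Its factor is at most $0.4$ if $\p\mid2$, and at most $q^{-1/2}(1+q^{-2})$ otherwise. For $D=24$, $q=5$ we also average at it. In all cases $V_1/V_0<4.9$.

For $D=148,725$ we have $h_2^+=1$, so $\bk(\sqrt{-\det V})$ ramifies at some prime, where $r,s$ are odd. There $f_\p\le0.75$, $0.51$, $0.31$ for $q=2$, $q=5$, $q\ge11$ respectively. This gives $V_1/V_0<4.7$.

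For $D=21$, the same bounds give $V_1/V_0<4.4$ if there are two or more bad primes, or one with $q\ge17$. So there is one bad prime, and $q=3$ or $5$. Since $2$ is good, $-\det V$ is a square modulo $4$, and its norm is $1$ modulo $4$. This excludes $q=5$. By (C) the type is $(5,1)$. This lattice is excluded in Sect.~\ref{e21}, which will finish the exclusions for Theorem \ref{th4}.

\subsection{The fields \eqref{F4} in dimensions $n\ge6$}

The values of $h_2^+b_n$ are at most as follows.
$$\begin{array}{c|ccccc}
D&12&13&17&49&81\\\hline
n=6&19.0&7.47&3.34&18.46&4.09\\
n=7&22.97&8.68&3.39&21.68&3.74\\
n\ge8&5.96&2.2&0.8&2.6&0.4
\end{array}$$
By \eqref{I1} and \eqref{fp}, only $D=12,13,49$ and $n=6,7$ need attention. For $D=13$, there is a bad prime, by (B) or because $\bk(\sqrt{\det V})$ ramifies. It has $f_\p<0.68$, so $V_1/V_0<6.3$.

Let $D=49$ and $n=7$. The only quadratic extension unramified at the finite primes not dividing $7$ is the cyclotomic field, which is totally complex. So $\bk(\sqrt{\det V})$ ramifies at a prime with $q\ge8$. There $f_\p<0.28$, and $V_1/V_0<6.2$.

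Let $D=49$ and $n=6$. By (B) and \eqref{I1}, there is exactly one bad prime, of type $(6,1)$ and with $q=7$ or $8$. We have $c_6<111.2$ and $m=3,7$. For $q=7$, \eqref{S2} gives
$$V_2/V_0\le111.2\bigl(1.02\,(0.1463+0.0117)+0.147\,(0.179+0.012)\bigr)<21.1 .$$
For $q=8$ it gives less than $18$. This contradicts \eqref{I2}.

Let $D=12$. The primes $\p_2,\p_3$ over $2,3$ are starred. It is enough to show that the sum over the allowed parities of the products of the local bounds is at most $0.331$. A bad prime with $q\ge11$ gives at most $0.326$, so suppose there is none.

For $n=7$, rule (A) gives odd $\kappa$ at $\p_2$ or at $\p_3$. In the first case $\kappa\ge5$, and we get less than $0.21$. In the second case $\det V$ is not a square modulo $2$, so both primes are bad with odd $r,s$. We get at most $0.516\cdot0.599+0.094\cdot0.043<0.314$.

For $n=6$, suppose both primes are bad. By (A), every pair of types gives less than $0.32$, except $(5,2)$ at $\p_2$ with $(6,1)$ at $\p_3$. In the part of rank $5$, take $M_0$ split. Its complement takes a given unit value modulo $\p_2^2$ with probability at most $3/8$, so $\rho_L(a)\le69/64$. By (B) the two signs differ, and we get at most
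$$\max(0.5391\cdot0.5988+0.0884\cdot0.0741,\ 0.5391\cdot0.556+0.2652\cdot0.0741)<0.3295 .$$
The other primes contribute at most $1.003$. So there is exactly one bad prime, $\p_2$ or $\p_3$, of type $(6,1)$ by (A) and (C). These two lattices are excluded in Sect.~\ref{e12}, which will finish the exclusions for Theorem \ref{th6}.

\section{The exceptional lattices}\label{exc}

Except in Sect.~\ref{e148}, we scale $Q$ so that some root has $Q=1$. Then $L$ is a maximal lattice. The space $V$ is determined by its determinant, its signatures and its Hasse invariants at the good primes. So, by uniqueness, we may use any model of $L$.

\subsection{The quartic field $D=725$, dimension $n=4$}

The field has narrow class number one and contains $\sqrt5$, and $2$ is inert. Let $M$ be the root lattice $H_4$ over $\bo$. It is even unimodular, with automorphism group $W(H_4)$. We have $V=\bk M\perp\bk w$, $Q(w)=-u$, where the unit $u$ is positive only for $\sigma^{(+)}$.

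For a $2$-adic vector $x\in M_2$ with $Q(x)=u$, define $L_x$ as $M\perp\bo w$ at the odd primes and as
$$\{z\in M_2\mid(z,x)\in2\bo_2\}+\bo_2\,(x+w)/2$$
at $2$. This is a maximal lattice, so it is isometric to $L$. It is preserved by $s_w$, and it determines and is determined by $x\bmod2$. Every class modulo $2$ with $Q\equiv u$ lifts to such an $x$. The lattice $M$ is the only even unimodular lattice containing $L_x\cap w^\perp$. Hence the pairs $(L_x,w)$ are classified by the orbits of $W(H_4)$ on these classes. The mirrors through $w$ correspond to the roots of $H_4$ orthogonal to $x$ modulo $2$.

Let $R\subset H_4$ be of type $A_2$ or $I_2(5)$. Modulo $2$, its orthogonal complement $\Pi$ is a plane over $\bff_4$, split in the first case and non-split in the second. The plane $\Pi\otimes\bff_{16}$ has $15$ vectors with $Q=u$. Of these, $12$, respectively $10$, are not proportional to a vector of $\Pi$. The $60$ pairs of roots of $H_4$ are distinct modulo $2$, so for such $x$ the roots through $w$ are exactly $R$. The group $O(\Pi)$ has order $6$, respectively $10$. We get at least $2+1=3$ inequivalent points $w$, which we move to $\partial\M$.

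At each of them, the longest element of $W(R)$ is a reflection $s_e$, and $-s_ws_e\in H$. This involution fixes a line, which meets $\M$ in a segment with endpoint $w$. The line is given by a plane isometric to $\langle1,-u\rangle$. Three endpoints give at least two different lines through $o$. The product of the two involutions is a rotation $g\ne1$ of a definite rational plane $U\perp o$.

Take a power $g_1$ of $g$ of prime order $l$, odd if possible. Then $l\in\{2,3,5\}$. For odd $l$, the discriminant field $E$ of $U$ is the cyclotomic extension of $\bk$ of level $l$. For $l=2$ it is $\bk(\sqrt{-1})$. This is clear if $4$ divides the order of $g$. Otherwise the two lines are perpendicular, and their directions have the same square class.

Put $N=L\cap U$. The projection of $L$ to $N^*/N$ is killed by $1-g_1$, and its cokernel is a quotient of $L^*/L\cong\bo/2$. So $\det N$ divides $2\mathfrak d_{E/\bk}$. Its ratio to $\mathfrak d_{E/\bk}$ is the square of an integral ideal. Hence $N$ is a primitive form belonging to the maximal order of $E$.

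Only one finite prime ramifies in $E/\bk$, so the class number of $E$ is odd by the ambiguous class number formula. The root discriminant of $E$ is at most $2\cdot725^{1/4}<10.4$, while a totally complex field of degree $\ge24$ has root discriminant above $10.6$ \cite{DyD}. So the class number is one, and $N$ represents a unit. The corresponding mirror contains the interior point $o$, a contradiction.

\subsection{The cubic field $D=148$, dimension $n=4$}\label{e148}

Here $\bk=\bq(\alpha)$, $\alpha^3-\alpha^2-3\alpha+1=0$, and the narrow class number is one. We have $(2)=\p^3$ with $\varpi=\alpha-1$. The prime $\p$ has type $(4,1)^-$ or $(3,2)^-$, and the others are good. There are three choices of $\sigma^{(+)}$.

\smallskip
{\it The case $\alpha\approx0.311$.} Put $\tau=\alpha^2-\alpha-2$. Then $\tau^2-4$ generates $\p^2$ and is positive only for $\sigma^{(+)}$. It is a non-residue modulo the prime $\p_5$ of norm $5$, which has the totally positive generator $\alpha+2$. Let $N$ be the lattice with the form $(\alpha+2)(X^2+\tau XY+Y^2)$. It has a basis $x,y$ with $Q(x)$ a unit at $\p$ and $v(Q(y))=v((x,y))=1$.

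Scale $Q$ so that $L$ is the part of larger rank at every prime. At the odd primes $N$ embeds in $L$, which contains two hyperbolic planes. At $\p$, it embeds with $y\in L'$. Indeed, put $x$ in a non-split unimodular plane $B$, take $x^*\in B$ with $(x,x^*)=1$, and put $y=(x,y)x^*+z$ with $z\in L'\cap B^\perp$. This is possible since $L'\cap B^\perp$ represents all elements of valuation one. The complement of $N$ has dimension $3$. So, by strong approximation for ${\rm Spin}(V)$, there is a global embedding with all these properties.

The line given by $N$ must be crossed by the mirror of some root $e$. Let $\bar e$ be the projection of $e$ to $\bk N$, and $c=Q(\bar e)/Q(e)$. All conjugates of $c$ lie in $(0,1]$. Locally, $\bar e$ lies in $N^*$. So $c$ is integral outside $\p\p_5$, and its valuation at $\p_5$ is odd and at least $-1$. At $\p$ we have $(e,y)\in\p$, and also $(e,x)\in\p$ if $e\in L'$. In both cases $v(c)\ge-1$.

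Since the norm of $c$ is at most $1$, its valuation at $\p_5$ is $-1$. Since the norm of $c(1-c)$ is positive and at most $1/64$, both $c$ and $1-c$ generate $(\p\p_5)^{-1}$. So a generator of $\p\p_5$ is a sum of two totally positive units, that is, of two squares. It is then a square modulo $2$, which is impossible for an element of valuation one.

\smallskip
{\it The cases $\alpha\approx2.170$ and $\alpha\approx-1.481$.} The unit $u=\alpha-2$, respectively $u=-\alpha$, is positive only for $\sigma^{(+)}$. In both cases $u\equiv1+\varpi\pmod{\p^2}$.

Scale $Q$ so that $L$ is the part of odd rank at every prime. At $\p$ there is a vector $e\in L$ with $Q(e)=1$ and $(e,L)\subset\p$. By strong approximation there is such a root. No root makes the angle $\pi/3$ with it, and no other odd $m$ is possible. So the roots orthogonal to $e$ generate a cocompact reflection group in $e^\perp\cong\langle1,1,1,-u\rangle$.

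This group preserves a lattice which is unimodular at the odd primes and regular at $\p$. As $\bk(\sqrt{-u})$ ramifies at $\p$, one of the parts has type $(3,1)$ and is maximal. Scaling by a totally positive generator of $\p$ does not change the space. Hence the maximal lattice $\Lambda$ of $e^\perp$ is reflective. It has $v(\det\Lambda)=6$.

Suppose a vector $w$ with $Q(w)<0$ lies on exactly one mirror $f^\perp$ of $\Lambda$, and $s_w$ preserves $\Lambda$. Then $-s_ws_f$ is a half-turn preserving the chamber, and its axis leaves the chamber at $w$. A finite subgroup of $O(3)$ has at most three orbits of rays fixed by rotations. So it is enough to find four inequivalent such points.

Write the space as $\bk^3\perp\bk w$, with $Q=x_1^2+x_2^2+x_3^2$ on $\bk^3$ and $Q(w)=-u$. The ternary space is anisotropic at $\p$. For $j=0,1$, put
$$\Lambda_j=\{z\in\bk_\p^3\mid Q(z)\in\p^{-j}\}=\varpi^{-1-j}\{y\in\bo_\p^3\mid y_1+y_2+y_3\in\p^{1+j}\}.$$
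Let $x\in\bk_\p^3$ and $Q(x)=u$. Since $u$ is not a square modulo $\p^2$, exactly one coordinate of $x$ is integral, and $(x,\Lambda_j)=\p^{1-j}$. Let $L_{x,j}$ be the standard lattice at the odd primes and
$$\{z\in\Lambda_j\mid(z,x)\in2\p^{-j}\}+\bo_\p\,(x+w)/2$$
at $\p$. The form $\varpi^jQ$ is integral on it, and its determinant has valuation $6$. So $L_{x,j}$ is similar to $\Lambda$. It is preserved by $s_w$, and it determines and is determined by $x\bmod2\Lambda_j$.

An isometry of $\bk^3$ which is integral at the odd primes also preserves $\Lambda_0$. These isometries form a finite group containing the group of the cube, so they are the signed permutations. They give all equivalences between the pairs $(L_{x,j},w)$ with fixed $j$, and all mirrors through $w$.

Let $x_1$ be the integral coordinate, and put $\xi=x_2+x_3$, $t=x_1+\xi$. The reflection in the first coordinate fixes $x\bmod2\Lambda_j$. Another reflection does so only if $\xi\in\p^{2-j}$. The class of $x$ modulo $2\Lambda_0$ is given by
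$$x_2\equiv\varpi^{-1}+a+b\varpi,\quad\xi\equiv\xi_0+\xi_1\varpi\pmod{\p^2},\qquad t\equiv1+t_1\varpi+t_2\varpi^2\pmod{\p^3},$$
with digits $0,1$. By Hensel's lemma, a class contains a solution of $Q(x)=u$ if and only if $Q(x)\equiv u\pmod{\p^4}$. This congruence reads
$$t_1\varpi^2-2\xi_0/\varpi+2(a+\xi_1+\xi_0a)\equiv u-1-2/\varpi^2\pmod{\p^4}.$$
The right side lies in $\p^2$. So $\xi_0,a,b,t_2$ are free, and they determine $t_1,\xi_1$. For $\xi_0=0$, exactly one value of $a$ gives $\xi_1=0$. Thus $12$ classes have $\xi\notin\p^2$.

The stabilizer of the first axis has order $16$, and $-1$ and the first reflection act trivially. So $j=0$ gives at least three inequivalent points. A solution with $\xi_0=1$ gives a fourth point for $j=1$. It is not equivalent to the others, since the valuation of its norm has the other parity. This is the required contradiction.

\subsection{The field $\bq(\sqrt{21})$, dimension $n=5$}\label{e21}

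Here and in Sect.~\ref{e12} we use Vinberg's algorithm \cite{Vin2}. Fix a point and a chamber of its stabilizer. A root whose mirror misses the point, directed away from it, gives a wall if and only if its products with the roots of all strictly nearer walls are non-positive. In both sections, all roots can be normalized to have $Q=1$ or $Q=\ve$, where $\ve$ is the fundamental unit.

Put $\ve=(5+\sqrt{21})/2$ and $\delta=\ve-1$, so that $\delta^2=3\ve$. Then $L=G\perp G\perp N$, where $G$ has a basis $a,b$ and $N$ has a basis $r,s$ with
$$Q(a)=Q(r)=1,\qquad Q(b)=Q(s)=\ve,\qquad(a,b)=-\delta,\qquad(r,s)=-\ve .$$
The lattice $G$ is unimodular, and the walls $a,b$ make the angle $\pi/6$. Start at the point $w=\ve r+2s$, whose walls are $r$ and the two pairs $a,b$.

Let a root $e$ have the component $m$ in $G\perp G$ and the coefficient $\beta>0$ at $s$. Put $x=(e,r)$. Then
$$4Q(m)+x^2=4Q(e)+\delta\beta^2,\qquad x\equiv\ve\beta\pmod2 .$$
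The distance from $w$ increases with $\beta^2/Q(e)$. Total positivity shows that $\beta^2/Q(e)<4$ only for $(Q(e),\beta)=(\ve,1),(1,1),(\ve,\delta)$. The right side is then $\ve^2$, $(\ve-2)^2$, $(2\ve-1)^2$, of norm at most $25$, and $x\ne0$. If $m\ne0$, the left side has norm at least $25$, with equality only when it is $5x^2$, which is not a square. So $m=0$, and the only wall among these roots is $s$.

Therefore the root $f=w-2b-\delta a$, with $Q(f)=1$ and $\beta=2$, gives a wall. Since $(f,s)=-\delta$, Lemma \ref{equal} gives $\ell(s)=\ell(b)$ for both copies of $b$. The similarity $a\mapsto b$, $b\mapsto\ve a$, $r\mapsto s$, $s\mapsto\ve r$ preserves $\M$, so also $\ell(r)=\ell(a)$ for both copies of $a$. With $\lambda=\ell(a)$ and $\mu=\ell(b)$, we find
$$Q(o)=\frac2\ve(\ve\lambda^2+\delta\lambda\mu+\mu^2)-\frac1\delta(\ve\lambda^2+\ve\lambda\mu+\mu^2)>0,$$
since all three coefficients are positive. But $o$ is a point of the hyperbolic space, a contradiction.

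\subsection{The field $\bq(\sqrt3)$, dimension $n=6$}\label{e12}

Put $\ve=2+\sqrt3$ and $\theta=1+\sqrt3$, so that $\theta^2=2\ve$. Let $\delta=\theta$ if the bad prime is $\p_2$, and $\delta=\sqrt3\,\ve$ if it is $\p_3$. Up to scaling by $\ve$, the lattice $L$ consists of the vectors $(t;x_1,\dots,x_6)\in\bo^7$ with all $x_i$ congruent modulo $\theta$ and $\sum x_i^2\in4\bo$. Its form is
$$Q=\tfrac14\sum x_i^2-\delta t^2 .$$
Indeed, the sublattice $t=0$ is even unimodular. Its root system is $B_6$. With the standard basis $\epsilon_i$, the simple roots are $e_i=\theta(\epsilon_{i+1}-\epsilon_i)$ for $i\le5$ and $e_6=-2\epsilon_6$. The other walls have $t>0$ and $x_1\ge\dots\ge x_6\ge0$, and we order them by $t^2/Q$. Total positivity of $Q+\delta t^2$ restricts $t$. Two roots with $Q=1$, $Q=\ve$ and product $-\ve$ span a unimodular lattice and make the angle $\pi/12$. We call them a {\it pair}.

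\smallskip
{\it The case $\delta=\theta$.} We have $t^2/Q<\theta^2$ only for $(Q,t)=(1,1),(\ve,\ve)$. The first gives $f_1=(1;\theta,\theta,0,0,0,0)$. The second gives the roots $\ve(1;y)$ with $\sum y_i^2=12$, that is,
$$y=(\sqrt3,\sqrt3,\sqrt3,1,1,1),\ (2,2,2,0,0,0),\ (2\sqrt3,0,\dots,0),\ (\theta,2,\sqrt3-1,0,0,0).$$
The first three are walls, and the last has positive product with $f_1$. Call the first one $f_2$. Then
$$f_3=(\theta;\theta^2,\theta,\theta,\theta,\theta,0),\qquad f_4=(\theta;\sqrt3\,\ve,\ve,\ve,\ve,1,1)$$
have $Q=1$ and non-positive products with all these walls, so they are walls. We have the pairs $(f_1,e_2)$, $(e_6,f_2)$, $(f_3,e_5)$, $(f_4,e_1)$, $(f_4,e_4)$. By Lemma \ref{equal}, $\ell$ takes one value $\lambda$ on $f_1,f_3,e_6$ and one value $\mu$ on $f_2,e_1,e_2,e_4,e_5$. But
$$f_3+\sqrt3\,\theta f_1-2f_2+\theta e_1+\ve e_2-\sqrt3\,e_4-2\sqrt3\,e_5-(5+2\sqrt3)e_6=0 .$$
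Hence $\theta\lambda+(\sqrt3-1)\mu=0$, which is impossible.

\smallskip
{\it The case $\delta=\sqrt3\,\ve$.} We have $t^2/Q<\ve$ only for $(Q,t)=(1,1),(\ve,\theta)$. The first gives the walls
$$(1;2\theta,0,\dots,0),\quad f_1=(1;\theta,\theta,\theta,\theta,0,0),\quad f_2=(1;\sqrt3\,\theta,\theta,0,0,0,0).$$
The second gives only $(\theta;\ve\theta,\ve\theta,0,0,0,0)$, which has positive product with $f_2$. Then
\begin{gather*}
g_1=\ve(1;\ve,\sqrt3,\sqrt3,\sqrt3,\sqrt3,1),\qquad g_2=\ve(1;\ve,3,1,1,1,1),\\
g_3=\ve(1;1+2\sqrt3,\sqrt3,1,1,1,1)
\end{gather*}
are walls. We have the pairs $(f_1,e_4)$, $(f_2,e_2)$ and $(e_6,g_i)$. By Lemma \ref{equal}, the point $o$ is orthogonal to $g_2-g_3$, $g_1-g_2$, $f_1-f_2$ and $e_2-e_4$. For its coordinates $o_i$ this means
$$o_1=\sqrt3\,o_2=o_3+o_4+o_5,\qquad(\sqrt3-1)o_1=o_3+o_4=o_2+o_5 .$$
These equations force $o_1=0$, so $o$ is not an interior point.

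\section{Examples}\label{examples}

The fields \eqref{F6} occur for $n=4$ and $n=6$, by Vinberg \cite{Vin2} and Bugaenko \cite{Bug1,Bug2}. We now give examples for the fields \eqref{F4}. We do not claim that all of them are new. Coxeter cubes are classified in \cite{JT}, and compact $4$-dimensional Coxeter polyhedra with eight facets in \cite{Bur}. Bugaenko \cite{Bug3} also worked over $\bq(\cos(2\pi/7))$.

We use two criteria of Vinberg \cite{Vin1,Vin3}. A polyhedron is compact if it has a vertex, that is, an elliptic subdiagram with $n$ nodes, and each subset of $n-1$ nodes of a vertex lies in exactly two vertices. It is then arithmetic over $\bk$ if its Gram entries are algebraic integers (for normals of square $2$), its cyclic products generate $\bk$, and the conjugate forms are definite. In each example the condition on subsets is read off from the list of vertices.

\subsection{The field $\bq(\sqrt{13})$, dimensions $n=4,5$}

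Put $\omega=(1+\sqrt{13})/2$. Take vectors $h_j$, $j\in\bz/6$, and $e_i,g_i$, $i\in\bz/3$, of square $2$. Their other non-zero products are
\begin{gather*}
(h_j,h_{j+2})=(e_i,g_{i+1})=-\omega,\qquad(h_j,h_{j+3})=-\omega-2,\\
(h_{2j},e_i)=(h_{2j+1},g_i)=(e_i,g_i)=-1 .
\end{gather*}
Decomposing under the rotations of the $h_j$ and of the index $i$, one finds that the Gram matrix has rank $6$. A basis is $D_4=\{h_0,e_0,e_1,e_2\}$ together with the orthogonal plane $\{h_1,h_5\}$. This plane is hyperbolic, and its conjugate is definite.

The vertices consist of $h_j,h_{j+1}$ and one element from each pair $\{e_i,g_{i+1}\}$. They have type $A_5$ or $D_4A_1$. So we get a compact arithmetic polyhedron in dimension $5$, combinatorially the product of a hexagon and a cube. The vectors $h_0,h_3,e_i,g_i$ have rank $5$ and give a $4$-dimensional cube over the same field.

\subsection{The fields $\bq(\sqrt3)$, $\bq(\cos(2\pi/7))$, $\bq(\cos(2\pi/9))$, dimension $n=4$}

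Each diagram has an involution $X\mapsto X'$, and all data are given up to this involution. The normals have square $2$. We write $XY\!:m$ for the angle $\pi/m$, and $XY=w$ for the product $-w<-2$. All other pairs are orthogonal.

\smallskip
For $\bq(\sqrt3)$ there are eight nodes, with
$$AP\!:12,\quad BA'\!:4,\quad PB,AC\!:3,\qquad BC=\sqrt{6+3\sqrt3},\quad CC'=2+2\sqrt3 .$$
The $17$ vertices are $APA'P'$, $APA'C'$, $APP'C'$, $PBA'C'$, $PBP'C'$, $PBA'B'$, $PBP'B'$, $ABA'B'$, $ABA'C'$, $ABP'C'$ and their images.

\smallskip
For $\bq(c)$, $c=2\cos(\pi/7)$, there are nine nodes, with $E=E'$. Put $w=2(c^2+c-1)$. We take
\begin{gather*}
AP\!:14,\quad A'B\!:7,\quad A'C,AE\!:3,\\
CB'=2c^2-2,\quad PP'=w,\quad CP'=2w\cos\tfrac\pi{14},\quad CC'=w^2/2 .
\end{gather*}
The $21$ vertices are $APA'B$, $APA'C$, $APBC$, $AA'BB'$, $PA'BB'$, $PA'CE$, $AA'CE$, $PBCE$, $ABCE$, $PA'B'E$, $PBB'E$ and their images.

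\smallskip
For $\bq(c)$, $c=2\cos(\pi/9)$, there are ten nodes, with
\begin{gather*}
AP\!:18,\quad A'B\!:9,\quad PP',A'C,B'C,AE\!:3,\\
CC'=c^2-1,\quad BB'=c+2,\quad CE=2c+2,\quad EB'=2c^2+2c,\\
EP'=2(c^2-1)\cos\tfrac\pi{18},\quad EE'=5c^2+10c+3 .
\end{gather*}
The $26$ vertices are $APA'B$, $APA'C$, $APBC$, $AA'BE$, $PA'BE$, $AA'CE'$, $AP'BC$, $AP'BC'$, $AP'CE'$, $ABC'E$, $PP'BC$, $PP'BC'$, $PBC'E$ and their images.

\smallskip
The symmetric and antisymmetric blocks of the Gram matrix have ranks $(3,2)$, $(3,2)$ and $(2,3)$ respectively. In each case a basis consists of $A,P$ and an orthogonal triangle, namely $A'P'C'$, $A'BC$ and $A'BC$. These are the arithmetic triangles $(2,3,12)$, $(2,3,7)$ and $(2,3,9)$. So the three groups are arithmetic over the stated fields.

\subsection{The field $\bq(\sqrt{17})$, dimension $n=4$}

Put $\omega=(1+\sqrt{17})/2$, $\beta=\omega+1$, $\gamma=\omega+2$ and $\ve=4+\sqrt{17}$. Consider the form $-\ve x_0^2+x_1^2+\dots+x_4^2$ over $\bz[\omega]$. Take the roots $e_i=\epsilon_{i+1}-\epsilon_i$ for $i\le3$, $e_4=-\epsilon_4$, and
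\begin{gather*}
e_5=(1;\beta,0,0,0),\quad e_{5'}=(2\beta;2\ve,\ve,\ve,\gamma),\\
e_6=(\omega-2;1,1,1,0),\quad e_{6'}=(3-\omega;1,1,0,0),\\
e_7=(3;\gamma,\gamma,\gamma,\beta),\quad e_8=(\gamma;\ve,\ve,\gamma,\gamma),\quad e_9=(\beta;\ve,\beta,\beta,\beta).
\end{gather*}
Their squares divide $2$. The pairs $e_5,e_6$ and $e_{5'},e_{6'}$ span orthogonal unimodular planes with the same Gram matrix. Exchanging these planes gives an involution $e_i\mapsto e_{i'}$ of the lattice, which fixes $e_8$ and $e_9$.

The sixteen roots so obtained have non-positive products. Up to the involution, the angle is $\pi/3$ for the pairs $12$, $23$, $37$, $33'$, and $\pi/4$ for $34$, $56$. All other pairs are orthogonal or divergent. The $49$ vertices are the following sets and their images, where one element is chosen from each bracket:
\begin{gather*}
4\,[1,5]\,[2,6']\,[3,6],\qquad7\,[1,3']\,[2,8]\,[3,6],\qquad9\,2\,[3,5']\,[5,3'],\\
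1\,6'\,8\,[3,6],\qquad2\,6\,5'\,[5,3'],\qquad5\,6\,5'\,6' .
\end{gather*}
So the polyhedron is compact and the form is reflective.

This finishes the proof of Theorems \ref{th4} and \ref{th6}.

\end{document}
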